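\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BR}{{\bf R}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\p}{{\bf p}}
\newcommand{\ph}{\hat{\bf p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newenvironment{Pf}{\medskip \noindent {\bf Proof: }}{$\diamondsuit$ \medskip}

\begin{document}
\title[Conformal vector fields with a distorted zero]{Conformal vector fields with a distorted zero on closed smooth Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed $C^\infty$ Lorentzian manifold of dimension at least three is conformally flat if it carries a conformal vector field whose divergence is nonzero at one of its zeros. This settles the Lorentzian Lichnerowicz conjecture for such vector fields. The statement was previously known for real-analytic metrics \cite{dfmpz}.
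\end{abstract}

\maketitle

\section{Introduction}

A vector field $X$ on a Lorentzian manifold $(M,g)$ is \emph{conformal} if $L_Xg$ is a multiple of $g$. It is \emph{essential} if it is not a Killing field of any metric conformal to $g$. The divergence of $X$ at a zero is independent of the metric, and we call the zero \emph{distorted} if this divergence does not vanish. A distorted zero is the most basic reason for a conformal vector field to be essential.

By the theorem of Ferrand and Obata \cite{ferrand,obata}, the round sphere is the only closed Riemannian manifold with an essential conformal vector field. D'Ambra and Gromov asked for a pseudo-Riemannian analogue \cite[Sec 6.2]{dag}. Frances found many closed Lorentzian manifolds with essential conformal flows, all conformally flat \cite{fr05}, and non-flat examples in every higher signature \cite{fr15}. The \emph{Lorentzian Lichnerowicz conjecture} says that a closed Lorentzian manifold of dimension $n\geq 3$ with essential conformal group is conformally flat. Its version for a single vector field is \cite[Conj 2]{dfmpz}. Compactness is needed: Alekseevsky constructed non-flat metrics on $\BR^n$ with homothetic flows fixing a point \cite{aleks}.

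The strongest published results assume that the metric is real-analytic.
\begin{itemize}
\item Frances and Melnick proved the conjecture in dimension three, for the identity component of the conformal group \cite{fm3d}. Melnick and Pecastaing proved that the conformal group is compact when $M$ is simply connected \cite{mp}.
\item Dumitrescu, Frances, Melnick, Pecastaing, and Zeghib proved that a conformal vector field which is essential near one of its zeros forces conformal flatness \cite[Thm 1.2]{dfmpz}. Their paper is devoted to distorted zeros, the remaining case having been settled in \cite{fm13}.
\end{itemize}
Less is known for smooth metrics.
\begin{itemize}
\item Flatness follows from an essential action of a large group, such as a nilpotent group of maximal degree \cite{fm10} or a group locally isomorphic to $\mathrm{SL}(2,\BR)$ \cite{pecastaing}.
\item For a single vector field, Frances showed that a contracting zero has a flat neighborhood \cite{fr12}. See \cite{fm13} for further local results.
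\end{itemize}
In \cite{dfmpz}, analyticity gives access to Gromov's stratification and spreads flatness from an open set to all of $M$. In the smooth category, flatness on an open set says nothing, by itself, about the rest of the manifold.

\subsection{Our result}

\begin{theorem}\label{main.thm}
Let $(M,g)$ be a closed, connected, $C^\infty$ Lorentzian manifold of dimension $n\geq 3$. If some conformal vector field on $M$ has a distorted zero, then $(M,g)$ is conformally flat.
\end{theorem}

A divergence-free linear vector field preserves the coordinate volume, and hence, if it is conformal, the metric in the conformal class with that volume. This gives the following consequence.

\begin{corollary}
On a closed, connected, smooth Lorentzian manifold of dimension at least three which is not conformally flat, a conformal vector field is inessential near each zero at which it is linearizable.
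\end{corollary}

One step of the proof resembles a construction of \v{C}ap and Melnick \cite{cm19}. They write flow-invariant tensors as products of eigen-sections of the flow divided by a homogeneous function, and they read off the regularity along the zero set of that function by counting degrees. They use this to construct deformations. In Section \ref{sec.geodesic}, the curvature near a fixed null geodesic is forced to be a tensor of this kind, with a degree too low for it to be bounded. In Sections \ref{sec.mixed} and \ref{sec.balanced}, eigen-sections of the tractor bundle take the place of analytic continuation.

Several ingredients are borrowed. Studying a flow through developments of curves goes back to \cite{no}, and was developed in \cite{fr12,fm13,cm13}. The division into contracting, mixed, and balanced zeros comes from \cite{dfmpz}, as does the plan of following the unstable null geodesic of a mixed zero. The special form of the curvature near a balanced zero appears in \cite{mp,dfmpz}. Saturating a set by stable and unstable curves is a standard device of hyperbolic dynamics.

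\begin{remark}
We do not prove the full conjecture. Theorem \ref{main.thm} says nothing about essential vector fields without distorted zeros, or about discrete essential groups.
\end{remark}

\section{Background}

From now on $M$ and $X$ are as in Theorem \ref{main.thm}, and $\{\varphi^t\}$ is the flow of $X$.

\subsection{Tractors}

The conformal structure determines the \emph{tractor bundle} $\T\to M$ \cite{beg,cs}. It carries a bilinear form $\la\ ,\ \ra$ of signature $(2,n)$, a metric connection $\nabla$ with curvature $K$, and an oriented null line subbundle $\LL$. Fix a Riemannian metric on $M$ and a Euclidean norm $|\cdot|$ on $\T$, and let $\p$ be the positive unit section of $\LL$. The map $\xi\mapsto\nabla_\xi\p$ identifies $TM$ conformally with $\LL^\perp/\LL$. We write $\approx$ for equality up to a factor which is bounded above and below.

Conformal maps lift to $\T$, preserving $\la\ ,\ \ra$, $\nabla$, and $\LL$. Let $F_t$ be the lift of $\varphi^t$, and let $P_t$ be parallel transport along the orbits of $X$. There is an $F_t$-invariant section $A$ of $\mathfrak{so}(\T)$ satisfying
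\begin{equation}\label{eqn.A}
F_t=P_t\circ e^{tA},\qquad \nabla_X\p\equiv A\p \pmod{\LL},\qquad \nabla_\xi A=\pm K(X,\xi)
\end{equation}
(see \cite{cap.def}). Thus the spectrum of $A$ is constant on orbit closures, and $A$ is parallel along any path on which $K=0$. Define $\Omega=\Omega(t,x)$ by $F_t\p=\Omega\,\p$. The conformal factor of $D_x\varphi^t$ is $\approx\Omega^{-1}$. A point is a zero of $X$ when $\p$ is an eigenvector of $A$, and it is distorted when the eigenvalue is nonzero.

\begin{lemma}\label{lem.proper}
$\inf_{x\in M}|F_t(x)|\to\infty$ as $|t|\to\infty$.
\end{lemma}

\begin{Pf}
The conformal group preserves a parallelization of the Cartan bundle, so it acts properly there. If $F_{t_k}(x_k)$ were bounded, a subsequence of $\varphi^{t_k}$ would converge, and the corresponding $F_{t_k}$ would be bounded at every point. At a distorted zero, however, $|F_t|=|e^{tA}|\to\infty$.
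\end{Pf}

\subsection{The curvature}

Let $W$ be the Weyl tensor if $n\geq4$, and the Cotton tensor if $n=3$. It vanishes to infinite order at a point exactly when $K$ does. The \emph{flat locus} is the interior of $\{W=0\}$. It is open and invariant.

Let $n\geq 4$. For a null vector $\xi$, the map $\eta\mapsto W(\xi,\eta)\xi$ induces an endomorphism of the Euclidean space $\xi^\perp/\BR\xi$. Its Hilbert--Schmidt norm $w(\xi)$ is conformally invariant, continuous, and homogeneous of degree two in $\xi$. The representation on Weyl tensors is irreducible, so $w\equiv0$ at a point only if $W=0$ there. Hence, for any conformal map $f$,
\begin{equation}\label{eqn.weight}
|W(x)|\leq C\,\|D_xf\|^2\,|W(fx)|.
\end{equation}
For $n=3$, the Cotton tensor satisfies the same estimate with one more factor on the right, namely the conformal factor of $D_xf$, which is $O(\|D_xf\|)$.

\subsection{Developments}

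Let $\Ein_x$ be the manifold of null rays in $\T_x$, with the metric induced by $|\cdot|$. The \emph{development} of a piecewise $C^1$ path $\gamma$ starting at $x$ is the curve in $\Ein_x$ obtained by transporting $\p(\gamma(s))$ back to $x$ along $\gamma$. Null geodesics are the paths which develop into null $2$-planes. A path is recovered from its development by solving an ordinary differential equation. Since $M$ is compact, this gives the following standard facts.
\begin{itemize}
\item[(D1)] Every curve in $\Ein_x$ starting at $\p(x)$, of length $\ell$ below a uniform bound, is the development of a unique path, whose length is at most $C\ell$.
\item[(D2)] A curve which is $C^1$-close to a development, possibly at a nearby base point, is again a development. The path and its parallel transport are Lipschitz functions of the curve, with constants uniform over paths of bounded speed.
\item[(D3)] If $\gamma$ has development $\beta$, and $f$ is conformal with lift $F$, then $f\circ\gamma$ has development $F\beta$. The derivative of $f$ at $\gamma(1)$ is that of $F:\Ein_x\to\Ein_{fx}$ at $\beta(1)$, composed with the transports along $\gamma$ and $f\circ\gamma$.
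\end{itemize}

Choose a null section ${\bf y}$ of $\T$ with $\la\p,{\bf y}\ra=1$, and identify $TM$ with $\{\p,{\bf y}\}^\perp$. For $\xi\in T_xM$, put
$$\beta_\xi(s)=\p+s\xi-\tfrac{s^2}{2}\la\xi,\xi\ra\,{\bf y},\qquad 0\leq s\leq 1.$$
For small $\xi$, let $e_x(\xi)$ be the endpoint of the path with this development. The maps $e_x$ are uniformly bi-Lipschitz charts on balls of a uniform radius.

\begin{lemma}\label{lem.volume}
For every $r>0$ there is $c>0$ with the following property. Let $I\in\T_x$ satisfy $\la I,\p\ra>0$. Consider the paths from $x$ of length at most $r$ whose development stays in $\{\la I,\cdot\ra>0\}$. Their endpoints fill a set of volume at least $c$.
\end{lemma}

\begin{Pf}
The function $\la I,\beta_\xi(s)\ra$ is positive whenever $\la I,\xi\ra\geq0$ and $\la\xi,\xi\ra\la I,{\bf y}\ra\leq0$. These conditions hold on half of the timelike cone or on half of the spacelike cone.
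\end{Pf}

\begin{lemma}\label{lem.jets}
Suppose $K$ vanishes to infinite order at $z$. Use the chart $e_z$, and trivialize $\T$ by transport along its rays. Then $\p$ is proportional to $\beta_\xi(1)$, and $A-A(z)$ vanishes to infinite order at $z$. The field $X$ has the same Taylor series as the field generated by $A(z)$ on $\Ein_z$. A conformal map fixing $z$ has the same Taylor series as the action of its lift on $\Ein_z$.
\end{lemma}

\begin{Pf}
The first claim is the definition of $e_z$. In a radial trivialization, the connection form is an integral of the curvature, so it vanishes to infinite order at $z$. Then $A$ is constant to infinite order by (\ref{eqn.A}), and so is the lift of a conformal map, which preserves $\nabla$. The last two claims follow because lifts preserve $\LL$.
\end{Pf}

\subsection{The types of distorted zeros}\label{sec.types}

Let $x_0$ be a distorted zero. Replacing $X$ by $-X$ if necessary, assume that $A\p=\nu\p$ at $x_0$, with $\nu>0$. At any point, let $E_\pm$ be the sum of the generalized eigenspaces of $A$ for the eigenvalues with positive, respectively negative, real part. These spaces are totally isotropic, so they have dimension at most two. The zero $x_0$ is therefore of one of four types:
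\begin{itemize}
\item \emph{contracting}: $\nu$ is simple and all other eigenvalues have smaller real part;
\item \emph{parabolic}: $\dim E_+=2$, and $A-\nu$ is nilpotent and nonzero on $E_+$;
\item \emph{mixed}: $A$ has a real eigenvalue greater than $\nu$;
\item \emph{balanced}: $\dim E_+=2$, and $A=\nu$ on $E_+$.
\end{itemize}
In the last three cases, consider the null geodesic through $x_0$ which develops into $E_+$. By (D3), $X$ is tangent to it, so $A$ is parallel along it by (\ref{eqn.A}).

\section{The curvature near a fixed null geodesic}\label{sec.geodesic}

\begin{proposition}\label{prop.geodesic}
Let $f$ be a conformal diffeomorphism of $M$ which fixes every point of a null geodesic segment $c$. If its conformal factor at a point $y\in c$ is not $1$, then $y$ lies in the flat locus.
\end{proposition}

\begin{Pf}
Let $F$ be the lift of $f$. Replacing $f$ by $f^{-1}$ if necessary, assume that $F\p=\Omega\p$ at $y$ with $\Omega>1$. Parametrize $c$ injectively by $|u|<\delta$, so that its development is $e_0+ue_1$, with $e_0=\p(y)$. Since $F$ is parallel along $c$, it equals $\Omega$ on the null plane $\Pi$ spanned by $e_0$ and $e_1$. It acts orthogonally on the definite space $\Pi^\perp/\Pi$, and by $\Omega^{-1}$ on $\T_y/\Pi^\perp$. Thus
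$$\Omega^{-j}F^j\longrightarrow \mathrm{pr}=\sigma_0\,e_0+\sigma_1\,e_1,\qquad \sigma_i=\la I_i,\cdot\ra,$$
where $I_0$ and $I_1$ span a null plane.

\emph{The eigen-sections.} Let $\beta$ be a curve from $\p(y)$ along which $\sigma_0>0$ and $u=\sigma_1/\sigma_0\in(-\delta,\delta)$. Then $F^j\beta$ converges in $C^1$ to the development of $c\circ u$. By (D2) and (D3), $\beta$ is the development of a path $\gamma$. Let $B$ be the open set of endpoints $x$ of all such paths. We have $f^jx\to c(u)$, and $\Omega^{-j}F^j(x)$ converges to $\mathrm{pr}$ composed with the transports along $\gamma$ and $c$. So the transports of $I_0$ and $I_1$ along $\gamma$ depend only on $x$, and they define parallel sections on $B$.

We now write $\sigma_i$ for the function $\la I_i,\p\ra$ on $B$, and $u=\sigma_1/\sigma_0$. By construction, a path starting in $B$ remains in $B$ as long as these functions, continued by parallel transport, satisfy $\sigma_0>0$ and $|u|<\delta$. Moreover $f(B)=B$, $u\circ f=u$, and $f^j\to c\circ u$ locally uniformly on $B$, together with first derivatives.

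If $n=3$, the conformal factor of $f^j$ tends to zero, so $W=0$ on $B$. Let $n\geq4$ and put $S(u)=w(c'(u))$. The invariance of $w$ gives, for all null $\xi$,
\begin{equation}\label{eqn.rational}
w(\xi)=S(u)\,du(\xi)^2=S(u)\,\frac{(\sigma_0\,d\sigma_1-\sigma_1\,d\sigma_0)(\xi)^2}{\sigma_0^4}.
\end{equation}
It suffices to prove $S(0)=0$, since $y$ can be replaced by any point of $c$. Suppose $S(0)\neq0$, and shrink $\delta$ so that $S$ is bounded below. As $W$ is bounded, (\ref{eqn.rational}) gives
\begin{equation}\label{eqn.lipschitz}
|du|\leq C\quad\mbox{on } B.
\end{equation}

\emph{The denominator tends to zero.} Let $L=\{u=0\}\subset B$, and fix $r<\delta/C$. By (\ref{eqn.lipschitz}), a path of length at most $r$ from $L$ stays in $B$ if $\sigma_0>0$ along it. Take a compact subset of $B$ whose complement in $B$ has volume less than the constant of Lemma \ref{lem.volume}. Every point of $L$ is then joined to this compact set, inside $B$, by a path of length at most $r$. Hence $I_0$ and $I_1$ are bounded on $L$, and $|I_0\wedge I_1|$ is bounded below.

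If $\sigma_0$ were bounded below on $L$, then $B$ would contain a uniform neighborhood of $L$, and $L$ would be compact. This is impossible, because $f(L)=L\neq\{y\}$ while $f^j\to y$ on $L$. So there are $x_k\in L$ converging to a point $z\in M$, with $\sigma_0(x_k)\to0$. We may assume that $I_i(x_k)$ converge to independent vectors $I_i\in\T_z$.

\emph{The degree count.} On $L$ we have $\sigma_1=0$ and $d\sigma_1=\sigma_0\,du$. In the limit, $I_1\perp\LL^\perp$, so $I_1=m\p$ with $m\neq0$. Also $I_0=m'\p+\eta$, with $\eta\in T_zM$ null and nonzero. For small $\epsilon>0$, choose $\xi\in T_zM$, bounded independently of $\epsilon$, with $\la\xi,\xi\ra=1$ and $\la\eta,\xi\ra=\epsilon$. Along $\beta_\xi$,
$$\sigma_1=-\tfrac12 ms^2,\qquad \sigma_0=\epsilon s-\tfrac12 m's^2.$$
Fix $s>0$ much smaller than $\epsilon$, and take $\xi_k\in T_{x_k}M$ converging to $\xi$. For large $k$, we have $\sigma_0>0$ along $\beta_{\xi_k}|_{[0,s]}$. The corresponding path has length $O(s)$, so it stays in $B$. At its endpoint, $|u|\geq |m|s/4\epsilon$. This contradicts (\ref{eqn.lipschitz}) when $\epsilon$ is small.
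\end{Pf}

\begin{remark}
For a flow with undistorted zeros, the same count produces deformations, as in \cite{cm19}. Consider the rays of the cone $2\sigma_0\eta_0+2\sigma_1\eta_1+|\zeta|^2=0$ in $\BR^{2,n}$, and the flow $(\eta_0,\eta_1)\mapsto(\eta_0-t\sigma_1,\eta_1+t\sigma_0)$. It is essential, having trivial derivative along the circle $\{\sigma_0=\sigma_1=0\}$. Put $u=\sigma_1/\sigma_0$ and $y=\zeta/\sigma_0$, and add the invariant tensor $\chi(u,y)\,\sigma_0^2\,du^2$ to the flat structure, where $\chi\neq0$ is smooth with compact support. On $\{\sigma_0=1\}$ the result is the pp-wave $2\,du\,d\eta_1+|dy|^2+\chi\,du^2$, which is not conformally flat. The support meets $\{\sigma_0=0\}$ only on the circle, at points where $\eta_1\neq0$. In the chart $\eta_1=1$ we have $du=-d\eta_0-y\cdot d\zeta+\frac12|y|^2d\sigma_0$, and similarly for $\eta_1=-1$. The coefficients of the added tensor are thus $\sigma_0^2$ times smooth, compactly supported functions of $(u,y)$, and the deformed structure is $C^{1,1}$.
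\end{remark}

\section{Contracting and parabolic zeros}\label{sec.contracting}

Call $A(x)$ \emph{proximal} if its eigenvalue of largest real part is a real number $\alpha>0$ which is either simple or has a Jordan block of size two. Let $I_\pm$ be eigenvectors for $\mp\alpha$. They are null and independent. As $t\to\infty$, the normalized map $e^{\pm tA}/|e^{\pm tA}|$ tends to a rank-one map with kernel $I_\pm^\perp$. So the derivative of $e^{\pm tA}$ on $\Ein_x$ tends to zero, uniformly on compact subsets of $\{\la I_\pm,\cdot\ra\neq0\}$.

We say that $x$ is \emph{captured forward} if $A(x)$ is proximal, $\la I_+,\p\ra\neq0$, and $P_t(x)$ is bounded for $t\geq0$. It is \emph{captured backward} if it is captured forward for $-X$.

A contracting zero is captured forward. At a parabolic zero, $e^{tA}$ contracts one side of $\p$ in the projectivization of $E_+$. The points on this side of the null geodesic of Section \ref{sec.types} have forward orbits inside a compact segment of that geodesic, and they are captured forward. The next proposition thus proves Theorem \ref{main.thm} for both types.

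\begin{proposition}\label{prop.captured}
If some point is captured, then $M$ is conformally flat.
\end{proposition}

\begin{Pf}
Let $x$ be captured forward, with $\la I_+,\p\ra>0$. Its \emph{basin} $B$ is the set of endpoints of paths from $x$ whose development stays in $\{\la I_+,\cdot\ra>0\}$. It is open and invariant. For such a path $\gamma$, the length of $\varphi^t\circ\gamma$ tends to zero by (\ref{eqn.A}), (D1), and (D3), and so does $\|D\varphi^t\|$ at the endpoint. By (\ref{eqn.weight}), $B$ is flat. Hence $A$ is parallel on $B$, and every point of $B$ is captured forward and has basin $B$.

Let $H$ be the holonomy of a loop in $B$ based at $x$. It commutes with $A$. The image of the loop under $\varphi^t$ has length tending to zero, and its holonomy is $F_tHF_t^{-1}=P_tHP_t^{-1}$. Since $P_t$ is bounded, $H$ is the identity. Thus parallel transport in $B$ does not depend on the path.

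Apply Lemma \ref{lem.volume} with $r=1$. Each basin has volume at least $c$, so there are finitely many basins, forward and backward. As in Section \ref{sec.geodesic}, each point of $B$ is joined inside $B$ to a fixed compact subset of $B$ by a path of length at most $1$. So parallel transport between points of $B$ is uniformly bounded. By continuity, at any $z\in\overline B$ the map $A(z)$ is proximal and $P_t(z)$ is bounded for $t\in\BR$. Therefore $z$ is captured, forward or backward, unless $\p(z)$ lies in
$$Y=\{\la I_+,\cdot\ra=\la I_-,\cdot\ra=0\}\subset\Ein_z .$$

Let $U$ be the union of all basins. A path starting in $U$ whose development avoids $Y$ cannot leave $U$: its first point outside $U$ would lie in the closure of a basin, and would be captured. The set $Y$ is a submanifold of codimension at least two. So for $x\in U$, the curve $\beta_\xi$ avoids $Y$ for almost every $\xi$, and $U$ is dense in a ball of uniform radius about $x$. Hence $\overline U$ is open, and $\overline U=M$.
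\end{Pf}

\section{Mixed zeros}\label{sec.mixed}

Let $R\subset M$ be the open set where $A$ has two real eigenvalues $\alpha>\beta>0$. Over $R$, the bundle $\T$ is the sum of the eigenlines $L_{\pm1}$ and $L_{\pm2}$, for $\pm\alpha$ and $\pm\beta$, and a positive definite bundle $E_0$. The splitting is preserved by $F_t$, which is bounded on $E_0$ and scales $L_i$ and $L_{-i}$ by inverse factors, up to bounded error. Let $p_i$ be the norm of the component of $\p$ in $L_i$. For $i=\pm1$ and $j=\pm2$, define the invariant sets
$$\mathcal P_{ij}=\{x\in R:\ \p\in L_i\oplus L_j\}.$$
A point of $R$ with $\p\in L_{\pm1}$ is captured. By Proposition \ref{prop.captured}, we may assume that there is no such point. The zeros of $X$ in $\mathcal P_{ij}$ are then the points with $\p\in L_j$, which we call \emph{saddles}.

\begin{lemma}\label{lem.photon}
Every point of $\mathcal P_{ij}$ other than a saddle lies in the flat locus.
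\end{lemma}

\begin{Pf}
Reversing time if necessary, assume $i=1$. The ratio $\varrho=p_1/(p_2+p_{-2})$ is multiplied under $\varphi^1$ by a definite factor greater than $1$ near the saddles, because $\alpha>\beta$. On the closure of an orbit in $\mathcal P_{1j}$, the points with small $\varrho$ are close to saddles. So $\varrho$ is bounded below along the forward orbit of our point, and its $\omega$-limit set contains a minimal set $\Lambda$ without zeros.

On $\Lambda$, both components of $\p$ are bounded below. Thus $F_t$ scales $L_1$ and $L_j$ by $\approx\Omega$, and $|F_t|\approx\max(\Omega,\Omega^{-1})$. By Lemma \ref{lem.proper}, $|\log\Omega(t,\cdot)|\to\infty$ uniformly on $\Lambda$. Since $\Lambda$ is connected and $\Omega$ is a cocycle, $\Omega$ grows or decays at a uniform exponential rate.

The field $X$ is null on $\Lambda$. The flow scales $X^\perp/\BR X$ by $\approx\Omega^{-1}$ and $TM/X^\perp$ by $\approx\Omega^{-2}$. So $\varphi^t$ or $\varphi^{-t}$ contracts the normal bundle of the flow uniformly along $\Lambda$. A long and close return to a small transversal disc is then a contraction of that disc, and it follows that $\Lambda$ is a periodic orbit.

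This orbit develops into $L_1\oplus L_j$, so it is a null geodesic. If $T$ is its period, then $\varphi^T$ fixes it pointwise, with $\Omega\neq1$. By Proposition \ref{prop.geodesic}, $\Lambda$ lies in the flat locus, which is open and invariant.
\end{Pf}

\begin{proposition}
If $X$ has a mixed zero, then $M$ is conformally flat.
\end{proposition}

\begin{Pf}
First let $x\in R$ be any point at which all four $p_i$ are nonzero. Then $\Omega(t,x)\approx|F_t(x)|\to\infty$. Along the orbit, the $E_0$-component of $\p$ is $O(\Omega^{-1})$, and $p_ip_{-i}\approx\Omega^{-2}$. So the $\omega$-limit set of $x$ lies in the union of the $\mathcal P_{ij}$. It cannot consist of saddles alone, for then $\varrho$ would tend to zero while being eventually increased by $\varphi^1$. By Lemma \ref{lem.photon}, $x$ lies in the flat locus.

The null geodesic of Section \ref{sec.types} through the mixed zero lies in $\mathcal P_{12}$, so the flat locus meets $R$. Let $U$ be a component of the flat locus meeting $R$, and let $z\in\overline U$. The spectrum of $A$ is constant on $\overline U$, so $z\in R$. By Lemma \ref{lem.jets}, the component of $\p$ in each $L_i$ has a nonzero Taylor series at $z$. Hence the points where all $p_i$ are nonzero are dense near $z$. Thus $W=0$ near $z$, and $z\in U$. We conclude that $U=M$.
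\end{Pf}

\section{Balanced zeros}\label{sec.balanced}

Assume now that $x_0$ is balanced, with eigenvalue $\nu$. We define a closed invariant set on which the curvature vanishes, and we show that it has no boundary.

\subsection{Eigen-sections of the tractor bundle}

Let $O$ be the open set where $\dim E_+=2$. Over $O$ there is a smooth invariant splitting $\T=E_+\oplus E_0\oplus E_-$, with $E_0$ positive definite. Write $\p=\p_++\p_0+\p_-$, and put
$$Q=\la\p_0,\p_0\ra=-2\la\p_+,\p_-\ra,\qquad Z=\{Q=0\},$$
$$\Delta=\{\p_+=0\}\cup\{\p_-=0\}\subset Z.$$
On $O\setminus Z$, the section $\ph=\p/\sqrt Q$ and its three components are invariant under $F_t$. Define, up to a common sign,
$$q_\pm\in E_\pm\cap\p_\mp^\perp,\qquad\mbox{with}\quad \la q_+,q_-\ra=1,\quad |q_+|=|q_-|.$$
Then $\{\ph_\pm,q_\pm\}$ is a basis of $E_\pm$, and
$$F_t\,q_\pm=a^{\pm1}q_\pm$$
up to sign, for a continuous positive cocycle $a=a(t,x)$.

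Consider a compact subset of $O\setminus\Delta$. There, $|\ph_\pm|\approx|q_\pm|\approx Q^{-1/2}$, and the lines of $q_\pm$ and $\p_\pm$ form an angle $O(Q)$. The logarithmic growth rate of a vector under $F_t$ is a Lipschitz function of its line. So along orbit segments in such a compact set,
\begin{equation}\label{eqn.a}
|\log a(t,x)|\leq C+C\left|\int_0^tQ(\varphi^sx)\,ds\right|.
\end{equation}

Call $A(x)$ \emph{balanced} if $x\in O$ and $A=\nu$ on $E_+$. Let $\Psi$ be the compact invariant set of points where $A$ is balanced and $K$ vanishes to infinite order. By Proposition \ref{prop.geodesic}, every point of $\Delta$ where $A$ is balanced lies in the flat locus; in particular, $x_0\in\Psi$. By Lemma \ref{lem.jets}, $Z$ is a smooth surface near $\Psi$.

A \emph{sphere path} from $x\in\Psi\setminus Z$ is a path whose development lies in
$$\{\ph_++\zeta+\ph_-:\ \zeta\in E_0,\ \la\zeta,\zeta\ra=1\}.$$
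Let $\Phi$ be the set of $x\in\Psi\setminus Z$ such that all sphere paths from $x$ stay in $\Psi$. It is invariant, and by (D2) it is closed in $\Psi\setminus Z$. Sphere paths from points of $\Phi$ stay in $\Phi$, because $A$ is parallel along them. Their speed is bounded by a constant times the speed of $\zeta$, so every curve in the above sphere is a development.

Spheres are small near $Z$. Therefore
\begin{equation}\label{eqn.interior}
\mbox{a point of $Z\cap\Psi$ in the flat locus is interior to $\overline\Phi$.}
\end{equation}
Fix open neighborhoods $N$ and $N'$ of $\Delta\cap\Psi$, with $\overline N\subset N'$ and $N'\setminus Z\subset\Phi$.

Let $\partial$ be the boundary of $\overline\Phi$. It is compact, invariant, and disjoint from $N'$. Since $\Phi$ is nonempty, Theorem \ref{main.thm} will follow once we show that $\partial$ is empty. Define the open invariant set
$$\V=\{W\neq0\}\ \cup\ \{x\notin\overline\Phi:\ x\mbox{ lies in the flat locus and $A(x)$ is balanced}\}.$$
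As $A$ is parallel on the flat locus, $\partial=\overline\Phi\cap\overline\V$.

\subsection{The cocycle along the boundary}

\begin{lemma}\label{lem.bounded}
Suppose that $x_k\to x\in O\setminus Z$, that $|t_k|\to\infty$, and that $\log a(t_k,x_k)$ is bounded. Suppose also that every accumulation point of $y_k=\varphi^{t_k}x_k$ in $Z$ belongs to $\Psi\setminus\Delta$. Then $x\notin\overline\V$.
\end{lemma}

\begin{Pf}
The $y_k$ stay in a compact subset of $O$, because the spectrum of $A$ is invariant. If $Q(y_k)$ were bounded below on a subsequence, $F_{t_k}(x_k)$ would be bounded, contrary to Lemma \ref{lem.proper}. After passing to a subsequence, $y_k\to y\in Z\cap\Psi\setminus\Delta$, and $a(t_k,x_k)\to a_\infty$. The maps $\sqrt{Q(y_k)}\,F_{t_k}$ then subconverge to a map $G:\T_x\to\T_y$ with
$$G(E_0)=0,\qquad G\ph_\pm=\p_\pm(y),\qquad Gq_\pm=c_\pm\,\p_\pm(y),\qquad |c_\pm|\leq Ca_\infty^{\pm1}.$$

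Let $\Xi\subset\Ein_x$ be the open set of rays which $G$ sends to combinations of $\p_+(y)$ and $\p_-(y)$ with positive coefficients. These combinations form the development of the orbit of $y$. Let $B$ be the open set of endpoints of paths from $x$ which develop in $\Xi$. By (D2) and (D3), for $x'\in B$ the derivatives $D_{x'}\varphi^{t_k}$ are bounded, and $\varphi^{t_k}x'$ converges to a point on the orbit of $y$, where $W=0$. By (\ref{eqn.weight}), $B$ is flat.

If $A(x)$ is not balanced, then $A$ is nowhere balanced on $B$. If $A(x)$ is balanced, then $B\subset\Psi$; since $G(E_0)=0$, sphere paths from $B\setminus Z$ stay in $B$, and so $B\setminus Z\subset\Phi$. In both cases $B\cap\V=\emptyset$.
\end{Pf}

For $x\in\Phi\setminus N$, let $\gamma^\pm_x$ be the null geodesic segment with development $\ph+sq_\pm$, $|s|\leq\epsilon$. Its length is $O(\epsilon)$. We fix a small $\epsilon>0$, independent of $x$.

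\begin{lemma}\label{lem.segment}
Let $x\in\Phi\setminus\overline N$. Follow the orbit of $x$ in one time direction until it first meets $\overline N$, or forever if it does not. Suppose that $a(t,x)\leq1$ at the final time in the first case, and for all large $|t|$ in the second. Then $\gamma_x^+\subset\Phi$. The same holds for $\gamma_x^-$, with $a^{-1}$ in place of $a$.
\end{lemma}

\begin{Pf}
If the orbit meets $\overline N$ at time $t$, then $\varphi^t\gamma_x^+\subset\gamma^+_{\varphi^tx}\subset N'\setminus Z\subset\Phi$, provided $\epsilon$ is small. Suppose now that the orbit avoids $\overline N$.

If $a(t,x)$ has a positive accumulation value, use the proof of Lemma \ref{lem.bounded} with $x_k=x$. There $|c_+|\leq C$, with $C$ independent of $x$. For small $\epsilon$, the development of $\gamma_x^+$ lies in $\Xi$, so $\gamma_x^+\subset B\setminus Z\subset\Phi$.

It remains to treat the case $a=a(t,x)\to0$. Let $\gamma$ be a path from $x$ whose development lies in the cylinder
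$$\{\ph_++\zeta+\ph_-+sq_+:\ \zeta\in E_0,\ \la\zeta,\zeta\ra=1,\ |s|\leq\epsilon\}.$$
The development of $\varphi^t\circ\gamma$ lies in the cylinder at $\varphi^tx$, with $s$ replaced by $as$. It is therefore $O(a)$-close in $C^1$ to the development of a sphere path of bounded speed. That path lies in $\Psi$. By (D2), $\varphi^t\gamma(1)$ is within $O(a)$ of $\Psi$.

We have $|F_t(x)|=O(a^{-1}Q^{-1/2})$, with $Q$ evaluated at $\varphi^tx$, while $F_t$ sends the vectors of the cylinder to vectors of norm $\approx Q^{-1/2}$. Let $x'$ be within distance $a^2$ of $\gamma(1)$. By (D3), $\|D_{x'}\varphi^t\|=O(a^{-1})$, and $\varphi^tx'$ is within $O(a)$ of $\Psi$. Since $W$ vanishes to infinite order on $\Psi$, (\ref{eqn.weight}) gives $|W(x')|=O(a^m)$ for every $m$. The function $a$ takes all small positive values, so $W$ vanishes to infinite order at $\gamma(1)$.

This holds at every point of $\gamma$, so $A$ is parallel along $\gamma$, and $\gamma\subset\Psi\setminus Z$. A piece of $\gamma_x^+$ followed by a sphere path is a path of this kind. Hence $\gamma_x^+\subset\Phi$.
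\end{Pf}

\begin{lemma}\label{lem.homoclinic}
Let $z\in\partial\setminus Z$. Then either $a(t,z)\to\infty$ as $|t|\to\infty$, or $a(t,z)\to0$ as $|t|\to\infty$. Moreover, $Q(\varphi^tz)\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{Pf}
By Lemma \ref{lem.bounded}, $|\log a(t,z)|\to\infty$ in each time direction. The same lemma gives $T>0$ such that $|\log a(t,x)|\geq1$ whenever $x\in\Phi$ is close to $z$, $|t|\geq T$, and the orbit of $x$ has not met $\overline N$ before time $t$. By continuity, $\log a(t,x)$ then has the same sign as $\log a(t,z)$.

Suppose that this sign is different in the two time directions. By Lemma \ref{lem.segment}, both $\gamma_x^+$ and $\gamma_x^-$ lie in $\Phi$ for all $x\in\Phi$ near $z$. Starting at $z$, move along a sphere path, then along the flow, then along $\gamma^+$, and then along $\gamma^-$. These moves stay in $\Phi$. Their directions at $z$ are $E_0\cap\p_0^\perp$, $A\p$, $q_+$, and $q_-$, which span $\LL^\perp/\LL$. So they fill a neighborhood of $z$, contrary to $z\in\partial$. This proves the first claim.

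Suppose $\varphi^{t_k}z\to z'\notin Z$, with $|t_k|\to\infty$. By the first claim, there are times $s_k$, of sign opposite to $t_k$, with $a(s_k,z)=a(t_k,z)$. Then $a(s_k-t_k,\varphi^{t_k}z)=1$. Lemma \ref{lem.bounded} gives $z'\notin\overline\V$, although $z'\in\partial$. This proves the second claim.
\end{Pf}

\subsection{The flow near the surface $Z$}

\begin{lemma}\label{lem.surface}
The set $Z\cap\partial$ is a finite union of periodic orbits. Each of these orbits $o$ has a compact neighborhood $\N$ such that:
\begin{enumerate}
\item $Z\cap\N\subset\Psi\setminus\Delta$, and $Z\cap\N\cap\overline\V=o$;
\item the points of $\V$ whose forward or backward orbit stays in $\N$ form a nowhere dense set.
\end{enumerate}
\end{lemma}

\begin{Pf}
On $Z\cap\partial$, both $\p_+$ and $\p_-$ are nonzero, so $X\neq0$. The map $F_t$ scales $\p_\pm$ by $\Omega$, and $\p_-$ annihilates $\p_+$. Hence $F_t$ scales $E_+/\BR\p_+$ by $\approx\Omega^{-1}$, and $\det F_t|_{E_+}\approx1$.

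\emph{The minimal sets.} By the theorem of Schwartz \cite{schwartz}, a compact minimal set without zeros of a $C^2$ flow on a surface is a periodic orbit or a torus component of the surface. Suppose that a minimal set in $Z\cap\partial$ is a torus. Over it, $E_+$ is a flat bundle with abelian holonomy, so it has a parallel, nonzero, trace-free endomorphism $Y$. By (\ref{eqn.A}), $Y$ commutes with $F_t$. The set where $\p_+$ is an eigenvector of $Y$ is closed and invariant. It is not the whole torus, because the line of $\p_+$ is not parallel along $Z$. So it is empty. Then $F_t$ scales the basis $\{\p_+,Y\p_+\}$ by $\Omega$. This forces $\Omega\approx1$, so $F_t$ is bounded, contrary to Lemma \ref{lem.proper}.

Each minimal set is therefore a periodic orbit $o$, and $o$ is a null geodesic. Let $T$ be its period, and let $y\in o$. By (\ref{eqn.interior}), $y$ is not in the flat locus, so $\Omega(T,y)=1$ by Proposition \ref{prop.geodesic}. Thus $F_T(y)$ is unipotent on $E_+$, and it is nontrivial there by Lemma \ref{lem.proper}.

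\emph{The return map.} Choose dual bases $e_1=\p_+,\ e_2$ of $E_+$ and $e^1,\ e^2=\p_-$ of $E_-$ at $y$. Then $F_Te_2=e_2+\kappa e_1$ and $F_Te^1=e^1-\kappa e^2$, with $\kappa\neq0$. In the chart of Lemma \ref{lem.jets}, take the transversal consisting of the rays
$$(e_1+y_1e_2)+\zeta+(e^2+y_2e^1),\qquad 2(y_1+y_2)+|\zeta|^2=0.$$
Put $(u,v)=(\kappa y_1,-\kappa y_2)$ if $\kappa>0$, and $(u,v)=(-\kappa y_2,\kappa y_1)$ if $\kappa<0$. Then $v-u=|\kappa||\zeta|^2/2$, and $(u,\zeta)$ are coordinates on the transversal. By Lemma \ref{lem.jets}, the return map is
\begin{equation}\label{eqn.return}
u\mapsto\frac{u}{1+u},\qquad v\mapsto\frac{v}{1+v},\qquad \zeta\mapsto\frac{J(u,v)\,\zeta}{\sqrt{(1+u)(1+v)}},
\end{equation}
where $J(u,v)$ is orthogonal, up to errors which vanish to infinite order at $y$. Up to such errors, $Q\approx v-u$. The inverse map has the same form, with $(u,v)$ replaced by $(-v,-u)$.

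Consider a forward orbit $(u_j,\zeta_j)$, other than $y$, which stays near $y$. If $v_j<|u_j|$ for some $j$, then $u_j<0$. This inequality then persists, and $|u_j|$ increases until the orbit leaves the neighborhood. So $v_j\geq|u_j|$ for all $j$. By (\ref{eqn.return}), $1/v_j=j+O(1)$, and the errors at step $j$ are $O(j^{-m})$ for every $m$.

Fix a large $j_0$, and suppose that $|u_j|\geq j^{-3}$ for some $j\geq j_0$. From then on, $1/u_j$ increases at each step by $1$ plus a summable error. This is impossible if $u_j<0$, as $|u_j|$ would overtake $v_j$. So $1/u_j=j+O(1)$, and $v_j-u_j=O(j^{-2})$. Thus $Q$ is integrable along the orbit. If the orbit is not in $Z$, then (\ref{eqn.a}) and Lemma \ref{lem.bounded} show that it avoids $\overline\V$.

\emph{Proof of (2).} By the above and by time symmetry, it suffices to consider the closed set of points whose forward orbit stays near $y$ with $|u_j|\leq j^{-3}$ for all $j\geq j_0$. We show that it has empty interior. For two such orbits, let $d_j$ and $h_j$ be the distances between their $u$- and $\zeta$-coordinates. Differentiating (\ref{eqn.return}) gives, for every $m$ and all large $j$,
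$$d_{j+1}\geq(1-Cj^{-3})\,d_j-j^{-m}h_j,\qquad h_{j+1}\leq(1+C_1/j)\,h_j+Cd_j .$$
Take $m=C_1+5$. For $j$ larger than some $j_1$, independent of the orbits, the inequality $h_j\leq j^{C_1+2}d_j$ passes from $j$ to $j+1$, and it implies $d_{j+1}\geq(1-(C+1)j^{-3})d_j$. Since $d_j\to0$, the equality $h_{j_1}=0$ forces $d_{j_1}=0$. So the $j_1$-th iterate of our set meets each line $\{\zeta=\mathrm{const}\}$ at most once, and the set has empty interior.

\emph{Proof of (1).} Consider the points near $y$ with $u>0$ and $|\zeta|^2<u$. Along their forward orbits, $1/u$ and $1/v$ both increase at each step by $1$ plus a summable error. These orbits therefore converge to $o$, with $Q$ integrable. By (\ref{eqn.a}) and Lemma \ref{lem.bounded}, this region is flat. The same holds for the corresponding region of the inverse map. On both regions $A$ is balanced, because they are joined to $y$ by paths along which $K=0$.

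The curve cut by $Z$ on the transversal is tangent to infinite order to $\{\zeta=0\}$. Near $y$, it thus lies in these two regions, apart from $y$ itself. Now (1) follows from (\ref{eqn.interior}).

Finally, every orbit in $Z\cap\partial$ accumulates on a minimal set $o$, and so equals $o$ by (1). These orbits are isolated in the compact set $Z\cap\partial$, so they are finite in number.
\end{Pf}

\subsection{End of the proof}

\begin{proposition}
If $X$ has a balanced zero, then $M$ is conformally flat.
\end{proposition}

\begin{Pf}
Suppose there is a point $z\in\partial\setminus Z$. Apply Lemma \ref{lem.homoclinic}, and assume that $a(t,z)\to\infty$; the other case is the same with $a^{-1}$ in place of $a$. By Lemmas \ref{lem.homoclinic} and \ref{lem.surface}, the orbit of $z$ converges to periodic orbits $o_\pm\subset Z\cap\partial$ as $t\to\pm\infty$. Let $\N_\pm$ be their neighborhoods from Lemma \ref{lem.surface}. Fix $T$ such that $\varphi^{\pm t}z$ is interior to $\N_\pm$ and $a(\pm t,z)>1$ for all $t\geq T$.

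By Lemma \ref{lem.surface}(2), there are $x_k\in\V$ converging to $z$ whose orbits leave $\N_+$ after time $T$ and leave $\N_-$ before time $-T$. Let $t_k^+>T$ and $t_k^-<-T$ be the first exit times, so that $t_k^\pm\to\pm\infty$. Put $a_k^\pm=a(t_k^\pm,x_k)$. We may assume that $\varphi^{t_k^\pm}x_k$ converges to a point $w_\pm\in\overline\V$ on the boundary of $\N_\pm$. By Lemma \ref{lem.surface}(1), $w_\pm\notin Z$. Also by (1), any accumulation point in $Z$ of the orbit segments between $t_k^-$ and $t_k^+$ lies in $\Psi\setminus\Delta$. So Lemma \ref{lem.bounded} applies to pieces of these segments.

If $a_k^+\leq1$ for infinitely many $k$, there are $\tau_k\in[T,t_k^+]$ with $a(\tau_k,x_k)=1$, and necessarily $\tau_k\to\infty$. Then $z\notin\overline\V$, which is false. Thus $a_k^+>1$ for large $k$, and likewise $a_k^->1$.

By symmetry, we may assume that $a_k^+\leq a_k^-$ for infinitely many $k$. For these $k$, choose $\tau_k\in[t_k^-,0]$ with $a(\tau_k,x_k)=a_k^+$. Then
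$$a(\tau_k-t_k^+,\varphi^{t_k^+}x_k)=1,\qquad \tau_k-t_k^+\to-\infty.$$
Lemma \ref{lem.bounded} gives $w_+\notin\overline\V$, a contradiction.

Hence $\partial\subset Z$, and $\partial$ is a finite union of circles by Lemma \ref{lem.surface}. Since $n\geq3$, the complement $M\setminus\partial$ is connected. The interior of $\overline\Phi$ is nonempty, and it is open and closed in $M\setminus\partial$. So $\overline\Phi=M$, and $K$ vanishes identically.
\end{Pf}

All four types of Section \ref{sec.types} have now been treated, and Theorem \ref{main.thm} is proved.

\end{document}
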